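\documentclass{amsart}
\usepackage{amssymb,mathtools}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem*}{Remark}
\def\R{\mathbb R}
\def\ep{\varepsilon}
\def\p{\partial}
\def\Imm{\operatorname{Imm}}
\def\Diff{\operatorname{Diff}}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\grad{\operatorname{grad}}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Lb{\underline L}
\def\bb{\mathfrak b}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cA{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Global geodesics of volume preserving immersions]{Global geodesics on the space of volume preserving immersions of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 58D15, 35Q35; Secondary 58B20, 35L72}
\keywords{Volume Preserving Immersions; Incompressible Membranes; Geodesic Equation; Global Existence; Scattering}

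\begin{abstract}
The geodesics of the $L^2$-metric on the space $\Imm_\mu(\R^2,\R^3)$ of volume preserving immersions are the motions of an ideal incompressible membrane without viscosity, bending stiffness or external forces. We prove that generic localized irrotational motions of small amplitude stay smooth for all time and scatter to linear waves. The tension, which is produced by the motion itself, stays positive and converges to the quotient of kinetic energy and excess area. The problem does not become linear as the amplitude tends to zero. Its limit is the geodesic flow of an infinite dimensional ellipsoid, which we solve for large data by inverse scattering.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}
Let $M$ be a manifold with a volume form $\mu$, let $(N,\bar g)$ be a Riemannian manifold, and let $\Imm_\mu(M,N)$ consist of the immersions $f$ with $\operatorname{vol}(f^*\bar g)=\mu$. This article is about the long time behavior of the geodesics of the $L^2$-metric on this space. For surfaces in $\R^3$ they are the solutions of
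\begin{equation}\label{geo}
f_{tt}=Tf.\grad^g(p)+p\,H\mathbf n,\qquad \operatorname{vol}(g)=\mu,\qquad g=f^*\bar g ,
\end{equation}
where $H\mathbf n$ is the mean curvature vector and the Lagrange multiplier $p$ is the tension.

Equation \eqref{geo} is the simplest model of a fluid membrane that keeps its area element. It is also the analogue in positive codimension of Euler's equation, which is the case $M=N$ \cite{Arnold,EM}. The manifold structure of the space and the geodesic equation were studied by Molitor \cite{Molitor} and by Bauer, Michor and M\"uller \cite{BMM}. In \cite{BMM} it is observed that the orthogonal projection onto $T\Imm_\mu$ loses derivatives, so that the method of Ebin and Marsden does not apply. The existence results of that article concern metrics of higher order and, in positive codimension, are local in time. For the $L^2$-metric on curves, local well-posedness is due to Preston \cite{Preston} for whips and to Iguchi and Takayama \cite{IT} for closed strings. For surfaces with viscosity and bending stiffness it is proved in \cite{WZZ,ALP}. We know of no global existence theorem for \eqref{geo} itself in which the surface moves, apart from special solutions.

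We will prove such a theorem for $M=\R^2$. It concerns geodesics of finite energy that are orthogonal to the orbits of $\Diff_\mu(M)$. These are the irrotational motions, and they represent the geodesics of the shape space $\Imm_\mu/\Diff_\mu$. For an open and dense set of compactly supported initial profiles, and for all small amplitudes, the geodesic exists forever and disperses; see Thm.~\ref{main} and Cor.~\ref{generic}. We do not treat vorticity, large amplitudes or closed surfaces.

The statement resembles the global existence theorems for timelike minimal surfaces \cite{Brendle,Lindblad} and for incompressible elasticity \cite{Lei}. There the flat state has a given wave speed, and small solutions are close to linear waves. Here no wave speed is given. The plane is minimal, so it is one of the immersions excluded from the manifold structure in \cite{BMM}. The graph of $\ep\eta$ obeys, as $\ep\to0$, the nonlinear equation
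\begin{equation}\label{model}
\eta_{tt}=P(t)\Delta\eta,\qquad P=\frac{\|\nabla\eta_t\|^2_{L^2}}{\|\Delta\eta\|_{L^2}^2},\qquad \int\nabla\eta\cdot\nabla\eta_t=0 ,
\end{equation}
which is the geodesic equation of the ellipsoid $\|\nabla\eta\|_{L^2}=\text{const}$ in $L^2(\R^2)$. The tension can change by an arbitrary factor, however small the amplitude is. Equations of this Kirchhoff type with a small nonlocal term were solved globally by Greenberg and Hu \cite{GH}, but \eqref{model} has no small parameter.

In Sects.~\ref{sec:graphs} and \ref{sec:L2} we state the theorem and reduce \eqref{geo} to a wave equation with nonlocal coefficients. In Sect.~\ref{sec:model} we solve \eqref{model}. The link between quadrics and spectral theory that we use goes back to Moser \cite{Moser}, Kn\"orrer \cite{Knorrer} and Deift, Lund and Trubowitz \cite{DLT}. The last step is Marchenko's argument in weighted spaces, cf.\ \cite{Zhou}. In Sect.~\ref{sec:decay} we prove decay for the full equation, assuming that the tension converges. We use Klainerman's vector fields and the null condition \cite{Klainerman}, Alinhac's ghost weight \cite{Alinhac} and the multiplier of Dafermos and Rodnianski \cite{DR}. In Sect.~\ref{sec:tension} we recover the convergence of the tension. A change of tension reflects part of the outgoing wave, and the reflected wave changes the tension again. This feedback is not small. It is described by a Volterra equation, which satisfies a stability condition like that of Penrose \cite{Penrose} for plasmas. We end with examples in Sect.~\ref{sec:ex}.

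\section{The space of volume preserving graphs}\label{sec:graphs}
We consider curves $f(t)$ of immersions whose images are the graphs of smooth functions $h(t,\cdot)$ with compact support, locally uniformly in $t$. We write $h_i=\p_ih$, $\p=(\p_t,\nabla)$ and $\Box=\p_t^2-\Delta$. The operators $\nabla$, $\div$, $\curl$, $\Delta$ are Euclidean, and $\|\cdot\|$ is the norm of $L^2(\R^2)$. In the coordinates of the graph
\[
g_{ij}=\delta_{ij}+h_ih_j,\quad \rho=\sqrt{1+|\nabla h|^2},\quad \mathbf n=\frac{(-\nabla h,1)}{\rho},\quad H=\div\frac{\nabla h}\rho=\frac{g^{ij}h_{ij}}\rho .
\]
The operator $\cD=\p_i(\rho g^{ij}\p_j\,\cdot\,)$ equals $\Delta$ outside a ball. Hence for compactly supported $G$ the equation $\cD\pi=G$ has a solution with $\nabla\pi\to0$ at infinity. It is unique up to a constant, and it is bounded if and only if $\int G=0$.

The particle above $x$ has velocity $V=(u,D_th)$, where $u(t,x)\in\R^2$ and $D_t=\p_t+u\cdot\nabla$. One recovers $f$ from $h$ and the flow of $u$, and the volume form is preserved if and only if $\rho_t+\div(\rho u)=0$. The \emph{kinetic energy} and the \emph{excess area} are
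\[
\cE=\frac12\int|V|^2\rho\,dx,\qquad \cA=\int(\rho-1)\,dx .
\]

The curve is \emph{horizontal}, i.e., orthogonal to the compactly supported divergence free tangent fields, if the tangential part of $V$ is a gradient: $g_{ij}u^j+h_th_i=\p_i\varphi$. The volume constraint then determines $u$ from $(h,h_t)$:
\begin{equation}\label{u}
u=g^{-1}(\nabla\varphi-h_t\nabla h),\qquad \cD\varphi=h_tH,\qquad \nabla\varphi\to0\ \text{ at infinity}.
\end{equation}
The energy is finite if and only if $\int h_tH=-d\cA/dt$ vanishes, and then $u=O(|x|^{-2})$. We call initial data $(h_0,h_1)\in C_c^\infty(\R^2)^2$ for $(h,h_t)$ \emph{admissible} if they satisfy this condition and $h_0\ne0$.

\section{The $L^2$-geometry}\label{sec:L2}
By a geodesic we mean a curve as above, of finite energy, that solves \eqref{geo} with a bounded tension $p(t,\cdot)$. The value of $p$ at infinity is not prescribed.

A \emph{profile} is a pair $(\eta_0,\eta_1)\in C_c^\infty(\R^2)^2$ with $\int\nabla\eta_0\cdot\nabla\eta_1=0$. It is \emph{nondegenerate} if, for every $\lambda>0$, the restrictions of the Fourier transforms $\hat\eta_0,\hat\eta_1$ to the circle $|\xi|=\lambda$ are linearly independent. We will see in Sect.~\ref{sec:ex} that such profiles are dense.

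\begin{thm}[{\bf Global existence and scattering}]\label{main}
There is an integer $\ell$ with the following property. Let $(\eta_0,\eta_1)$ be a nondegenerate profile supported in a ball $B$. Then there are $\ep_0,C>0$ such that, for $0<\ep\le\ep_0$ and all admissible data supported in $B$ with
\[
\|h_0/\ep-\eta_0\|_{H^{\ell+2}}+\|h_1/\ep-\eta_1\|_{H^{\ell+1}}\le\ep_0,
\]
the horizontal geodesic with these data exists for all $t\in\R$ and is smooth and unique. It satisfies $p\ge1/C$ and, with $\jb t=(1+t^2)^{1/2}$,
\[
|\p h|\le C\ep\jb t^{-1/2},\qquad |u|\le C\ep^2\jb t^{-1},\qquad |p-\cE/\cA|\le C\jb t^{-8/5}.
\]
There are finite energy solutions $h^\pm$ of $h_{tt}=(\cE/\cA)\Delta h$ with $\|\p(h-h^\pm)\|\to0$ as $t\to\pm\infty$.
\end{thm}

\begin{rem*}
Only the height of the surface has to be small. The speed of a geodesic can be changed at will by rescaling time.
\end{rem*}

The proof will be completed at the end of Sect.~\ref{sec:tension}.

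\subsection{The geodesic equation}
Put $A_{ij}=\p_iu^j+h_j\,\p_iD_th$.

\begin{lem}\label{reduce}
The horizontal geodesics with admissible data are exactly the solutions, with $p$ bounded, of \eqref{u} and
\begin{gather}
h_{tt}+2u\cdot\nabla h_t+(u^iu^j-pg^{ij})h_{ij}=0,\label{wave}\\
\cD p-\rho H^2p=\rho\,g^{ik}g^{jl}A_{ij}A_{lk}-\rho^{-1}g^{ij}\,D_t(h_i)\,D_t(h_j).\label{p}
\end{gather}
Along them $\cE$ and $\cA$ are constant, and $\rho D_tu^i=\p_j(p\rho g^{ij})$. The function $\tilde p=p-|u|^2/2$ is harmonic outside $\supp h$.
\end{lem}

\begin{proof}
The normal part of \eqref{geo} is \eqref{wave}, and its first two components give the equation for $D_tu$. Differentiating the constraint $g^{ij}\p_if_t\cdot\p_jf=0$ in time shows that, for every volume preserving curve, $\rho$ times the surface divergence of $f_{tt}$ is the right side of \eqref{p}. So \eqref{geo} implies \eqref{p}. Outside $\supp h$ the field $u$ is the gradient of a harmonic function, and \eqref{p} reads $\Delta p=\Delta|u|^2/2$.

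Conversely, assume \eqref{u}, \eqref{wave} and \eqref{p}. Differentiating $f_t\cdot df=d\varphi$ along the flow shows that the tangential part of $f_{tt}$ is the gradient of $\pi=D_t\varphi-|V|^2/2$. Its normal part is $pH\mathbf n$. Comparing its surface divergence with \eqref{p} gives $\cD(\pi-p)=0$. Thus $\pi-p$ is constant and \eqref{geo} holds.

Outside $\supp h$ we now have $u_t=\nabla\tilde p$. This field has no flux through large circles, because $\tilde p$ is bounded. Hence the flux $\int h_tH$ of $u$ remains zero, so $\cA$ is constant and $u=O(|x|^{-2})$. Finally, $d\cE/dt$ is the flux of $pu$ at infinity, which vanishes.
\end{proof}

\subsection{Local well-posedness}

\begin{lem}\label{local}
Let admissible data be given for which $pg^{-1}-u\otimes u$ is uniformly positive definite. Then \eqref{u}--\eqref{p} has a unique smooth local solution. It continues as long as this matrix stays uniformly positive, $\|\Delta h\|$ stays away from zero, and $\supp h$ and $\|\p h\|_{H^4}$ stay bounded.

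In the situation of Thm.~\ref{main}, let $\ell\ge4$ and suppose that \eqref{model} has a smooth solution on $[0,T_0]$ with data $(\eta_0,\eta_1)$ and $P>0$. Then $h$ exists on $[0,T_0]$ for small $\ep_0$. As $\ep_0\to0$ we have, uniformly on $[0,T_0]$, $\p h/\ep\to\p\eta$ in $H^\ell$ and $(u,p)\to(0,P)$ in $W^{1,\infty}$.
\end{lem}

\begin{proof}
Fix a large ball $B'$ and $k\ge3$. Write $(h,h_t)=\ep(v,v')$, where $(v,v')\in H^{k+1}\times H^k$ is supported in $B'$ and $v\neq0$. By \eqref{u} and elliptic regularity, $u/\ep^2\in H^k(B')$ is a smooth function of $(\ep,v,v')$, including $\ep=0$.

Equation \eqref{p} has the form $\cD\tilde p-\rho H^2\tilde p=\ep^2G$, where $G\in H^{k-2}$ is supported in $B'$ and is smooth in $(\ep,v,v')$. Write $\tilde p=p_0+\ep^2\pi$ with a constant $p_0$ and $\int_{B'}\pi=0$. We have to solve
\[
\cD\pi=\rho(H/\ep)^2(p_0+\ep^2\pi)+G,\qquad \int\big(\rho(H/\ep)^2(p_0+\ep^2\pi)+G\big)=0 .
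\]
This linear system for $(p_0,\pi)$ has index zero. We have $H/\ep\not\equiv0$, since $\int vH/\ep=-\int|\nabla v|^2/\rho$. So the system is injective: for $\ep>0$ multiply by $\tilde p$ and integrate, and for $\ep=0$ use the second equation. Therefore $p\in H^k(B')$ is smooth in $(\ep,v,v')$ as well, and $p=\|\nabla v'\|^2/\|\Delta v\|^2$ at $\ep=0$. By the elliptic and Moser estimates, these maps are tame and Lipschitz on bounded sets on which $\|\Delta v\|$ is bounded below.

Thus \eqref{wave} is a wave equation for $v$ whose coefficients are as regular as $\p v$, and at $\ep=0$ it is the evolution equation in \eqref{model}. The usual iteration for quasilinear wave equations \cite{HKM} applies. For $k\ge4$ it is bounded in $H^{k+1}\times H^k$ and contracts in $H^k\times H^{k-1}$, and the supports grow at finite speed. It gives the continuation criterion, persistence of regularity, and Lipschitz dependence on $\ep$ and the data in the lower norm. Outside $B'$ the convergence of $(u,p)$ follows from the maximum principle.
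\end{proof}

\section{The limit of small amplitude}\label{sec:model}

\begin{thm}[{\bf Geodesics on the ellipsoid}]\label{ellipsoid}
For every nondegenerate profile, \eqref{model} has a smooth solution for all $t\ge0$. The functions $P$ and $\|\Delta\eta\|$ are bounded above and below by positive constants, $P'$ is integrable, and for every $\delta>0$
\[
P(t)=\|\eta_1\|^2/\|\nabla\eta_0\|^2+O(t^{-2+\delta}).
\]
\end{thm}

\begin{proof}
\emph{Step 1: a Dirac system.} Put $c=\sqrt P$, $ds=c\,dt$ and $\beta=c_s/c$. For $\lambda\in\R$ and $\omega\in S^1$ let $a_\pm=c^{1/2}(\hat\eta_s\pm i\lambda\hat\eta)(\lambda\omega)$. The wave equation in \eqref{model} says that $(a_+,a_-)$ solves, with $z=\lambda$,
\begin{equation}\label{dirac}
\p_sy_1=izy_1-\tfrac12\beta y_2,\qquad \p_sy_2=-izy_2-\tfrac12\beta y_1 .
\end{equation}
Define
\[
n=|\lambda|\int|a_+|^2d\omega=|\lambda|\int|a_-|^2d\omega,\qquad m=|\lambda|\int a_+\bar a_-\,d\omega .
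\]
Both are $|\lambda|$ times a Schwartz function, $n$ is even, $m(-\lambda)=\overline{m(\lambda)}$, and
\begin{equation}\label{nm}
\p_sn=-\beta\Re m,\qquad \p_sm=2i\lambda m-\beta n .
\end{equation}
Nondegeneracy means $|m|<n$ for $\lambda\ne0$. It persists, because the flow of \eqref{dirac} is invertible and independent of $\omega$.

Let $n_j=\int\lambda^jn\,d\lambda$ and $m_j=\int\lambda^jm\,d\lambda$. Up to nonzero constants, $m_0/c$, $m_1/c$ and $m_2/c$ are $\|\eta_s\|^2-\|\nabla\eta\|^2$, $\int\nabla\eta\cdot\nabla\eta_s$ and $\|\nabla\eta_s\|^2-\|\Delta\eta\|^2$. So the other two equations in \eqref{model} say $m_1=m_2=0$. By \eqref{nm} these conditions are propagated if we take the real number $\beta=2im_3/n_2$.

With this choice \eqref{dirac} is a semilinear equation in weighted $L^2$-spaces, which can be solved as long as $\beta$ is bounded. By \eqref{nm}, $n_2$ is constant, $\beta_s=-4m_4/n_2$, and $n_4-n_2\beta^2/8$ is constant. Since $|m_3|^2\le n_2n_4$, we have $n_2\beta^2/8\le n_4/2$. Hence $n_4$ and $\beta$ are bounded, and the solution exists for all $s\ge0$.

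\emph{Step 2: the reflection coefficient.} For $\Im z\ge0$ let $\mathsf N$, $\mathsf M_+$, $\mathsf M_-$ be the Cauchy transforms $\int\lambda^2(\cdot)(\lambda-z)^{-1}d\lambda$ of $n$, $m$, $\bar m$. As $m_2=0$, \eqref{nm} gives
\[
\p_s\mathsf N=-\tfrac12\beta(\mathsf M_++\mathsf M_-),\qquad \p_s\mathsf M_\pm=\pm2iz\mathsf M_\pm-\beta\mathsf N .
\]
It follows that $\mathsf M_+y_2^2-2\mathsf Ny_1y_2+\mathsf M_-y_1^2$ is constant along every solution of \eqref{dirac}. Consider the polynomial
\[
Q(\zeta)=\frac{(z+i)^2}{z}\,\big(\mathsf M_+\zeta^2-2\mathsf N\zeta+\mathsf M_-\big).
\]
Since $n_1=m_1=0$, its coefficients are constants plus Cauchy integrals of $\lambda^jn$, $\lambda^jm$, $\lambda^j\bar m$ with $1\le j\le3$. Fix $2<\gamma<5/2$. As $\lambda|\lambda|\in H^\gamma_{\rm loc}$, the coefficients lie in $\mathbb C+H^\gamma(\R)$ on the real axis, and they are continuous on the closed half plane including $z=\infty$. There $Q=2n_2\zeta$. For $|\zeta|=1$,
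\[
\frac{Q(\zeta)}\zeta=-\frac{2(z+i)^2}z\int\frac{\lambda^2\,(n-\Re\zeta m)}{\lambda-z}\,d\lambda .
\]
The integral has positive imaginary part for $z\ne0$, by nondegeneracy. At $z=0$ the right side equals $2\int(n-\Re\zeta m)>0$. So $Q$ never vanishes on the unit circle. By continuity it has exactly one root $\zeta(s,z)$ in the unit disc, and this root is a holomorphic function of the coefficients. Thus $\zeta(s,\cdot)$ is holomorphic, has boundary values in $H^\gamma(\R)$, and $\sup_z|\zeta|<1$. Expanding at infinity,
\begin{equation}\label{zeta}
\zeta(s,z)=\frac{\bar m_3}{2n_2z}+O(|z|^{-2})=\frac{i\beta(s)}{4z}+O(|z|^{-2}).
\end{equation}

\emph{Step 3: decay of $\beta$.} Let $\mathcal H$ be the $L^2$-Hardy space of the upper half plane, $\Pi$ the projection onto it, and $\zeta_0=\zeta(0,\cdot)$. Put
\[
\Theta=\exp\Pi\log(1-|\zeta_0|^2),\qquad \mathcal R=-\bar\zeta_0\,\Theta/\bar\Theta=\int_\R\Phi(x)e^{-izx}dx\qquad(z\in\R).
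\]
Then $|\Theta|^2=1-|\zeta_0|^2$ and $\mathcal R\in H^\gamma$, so $\jb x^\gamma\Phi\in L^2$.

Let $y$ solve \eqref{dirac} with $y(0)=(1,\zeta_0)/\Theta$. By Step 2, $|y_1|=|y_2|$ is impossible, and so $y_2=\zeta y_1$ for all $s$. Hence $y=e^{izs}(v_1,v_2)$ with
\[
v_1=\Theta^{-1}\exp\Big(-\frac12\int_0^s\beta\zeta\Big)\in1+\mathcal H,\qquad v_2=\zeta v_1\in\mathcal H .
\]
For real $z$, $(\bar y_2,\bar y_1)+\mathcal R\,(y_1,y_2)$ is the solution with initial value $(0,\Theta)$. After multiplication by $e^{izs}$ it solves $\p_sy_1=2izy_1-\beta y_2/2$, $\p_sy_2=-\beta y_1/2$. By iteration and one integration by parts it extends to a bounded holomorphic function of the form $(0,\Theta)+O(|z|^{-1})$. Therefore
\[
(\bar v_2,\bar v_1)+\mathcal Re^{2izs}(v_1,v_2)\in\mathcal H\times(1+\mathcal H).
\]
Write $v_1-1$ and $v_2$ as $\int_0^\infty\check v_j(x)e^{izx}dx$. The negative frequencies give, for $x>0$,
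\begin{align*}
\overline{\check v_2(x)}&=-\Phi(2s+x)-\int_0^\infty\Phi(2s+x+x')\,\check v_1(x')\,dx',\\
\overline{\check v_1(x)}&=-\int_0^\infty\Phi(2s+x+x')\,\check v_2(x')\,dx' .
\end{align*}
The integral operator has norm at most $\|\Phi\|_{L^1(2s,\infty)}$, which tends to zero. So $\|\check v_j\|_{L^2}\le Cs^{-\gamma}$ for large $s$, and $|\check v_2(x)|\le|\Phi(2s+x)|+Cs^{-2\gamma}$. By \eqref{zeta}, $\beta(s)=4\lim_{\tau\to\infty}\tau\int_0^\infty\check v_2e^{-\tau x}dx$. At Lebesgue points of $\Phi$ this yields $|\beta(s)|\le4|\Phi(2s)|+Cs^{-2\gamma}$, and hence $\int_s^\infty|\beta|\le Cs^{1/2-\gamma}$.

Thus $c$ converges at this rate to a positive limit, and $t$ is comparable to $s$. The quantity $c\|\Delta\eta\|^2$ is a multiple of the constant $n_2$. By \eqref{nm}, $e^{-2i\lambda s}m$ converges in $L^1$, so $m_0\to0$. Since $\|\eta_t\|$ and $\|\nabla\eta\|$ are conserved, this identifies the limit of $P$.
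\end{proof}

\section{Decay estimates}\label{sec:decay}
We return to the situation of Thm.~\ref{main}. By time reversal it suffices to consider $t\ge0$. As $\ep_0\to0$ we have $\cE/\cA\to\|\eta_1\|^2/\|\nabla\eta_0\|^2$. After rescaling time, in $h$ and in $\eta$, we may therefore assume
\[
\cE=\cA,\qquad P(\infty)=1 .
\]
Put $q=p-1$. We use polar coordinates $x=r\omega$ with angle $\theta$, and
\begin{gather*}
\sigma=t-r,\qquad L=\p_t+\p_r,\qquad \Lb=\p_t-\p_r,\\
S=t\p_t+r\p_r,\qquad\Omega=\p_\theta,\qquad\Lambda_i=t\p_i+x_i\p_t .
\end{gather*}
The letter $Z$ stands for any of $1,\p,S,\Omega,\Lambda_i$. We write $|\phi|_0$ and $|\phi|_1$ for the norms of $\theta\mapsto\phi(t,r,\theta)$ in $L^2(S^1)$ and in the Banach algebra $H^1(S^1)$. These are functions of $(t,r)$. Let
\[
\mathcal C[\phi]^2=\|S\phi+\phi\|^2+\|\Omega\phi\|^2+\sum_i\|\Lambda_i\phi\|^2,\qquad X_k=\frac1\ep\sum_{\phi}\big(\mathcal C[\phi]+\|\p\phi\|\big),
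\]
where the last sum is over $\phi=\nabla^\alpha\Omega^jh$ with $|\alpha|\le k$ and $j\le1$.

Fix a small $\delta>0$ and $\ell\ge300/\delta+2$. In this and the next section we assume, for $1\le t\le T$ with $T\ge2$,
\begin{equation}\label{B}\tag{B}
\begin{gathered}
\supp h(t)\subset B_t:=\{r\le t+K\},\qquad p\ge1/K,\qquad \|\Delta h\|\ge\ep/K,\\
\|\p h\|_{H^\ell}\le K\ep t,\qquad X_0\le Kt^\delta,\qquad |q|_1\le Kt^{-8/5}\ \text{ on }B_t .
\end{gathered}
\end{equation}
We choose $K\ge4$ so large that $(\ep\eta,P)$ satisfies \eqref{B} with $K/2$ for all $t\ge1$, and that a front starting at $\p B$ with speed $\sqrt P$ stays in $r\le t+K/2$. This is possible by Thm.~\ref{ellipsoid}. Indeed, all energies of $\eta$ and $\Omega\eta$ are bounded since $P'\in L^1$, and \eqref{conf} with $\Box\eta=(P-1)\Delta\eta$ bounds $X_0$.

Constants in $\lesssim$ may depend on $K$, $\delta$, $\ell$, but not on $T$ or on the small number $\ep$. We write $t^{a+}$ for $t^{a+C\delta}$ with an absolute constant $C$, and we take $\delta$ so small that all these $C\delta$ are below $1/100$. Note that $\jb r\jb\sigma\gtrsim t$.

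\subsection{Null expressions}
A \emph{null expression of order $j$} is a smooth function of $(\p h,\nabla\p h)$ that vanishes to order $j$ at zero, and that vanishes identically on every plane wave, i.e., whenever $h$ is a function of $e\cdot x-t$ with $|e|=1$.

\begin{lem}\label{basic}
Let $\bb=\ep^{-1}\sum_{|\alpha|\le90}|\nabla^\alpha\p h|_1$. For $|\alpha|\le90$ and $j\le1$,
\begin{gather*}
\|\Omega^jZ\nabla^\alpha h\|+\jb r^{1/2}|Z\nabla^\alpha h|_1\lesssim\ep t^{0+},\\
\bb\lesssim t^{0+}\jb r^{-1/2}\jb\sigma^{-1},\qquad \int\jb\sigma^2\bb^2\,r\,dr\lesssim t^{0+}.
\end{gather*}
A null expression $G$ of order $j\ge2$ satisfies $|\nabla^\alpha G|_1\lesssim\ep^jt^{-1+}\jb r^{-1/2}\bb^{j-1}$ for $|\alpha|\le80$.
\end{lem}

\begin{proof}
We have $t\int hh_t=\int h(Sh+h)$. Hence $\frac d{dt}\|h\|\lesssim\ep t^{\delta-1}$, and so $\|\Omega^jZh\|\lesssim\ep t^\delta$. The bound on the support gives $\|\Omega^jZh\|_{H^{\ell-2}}\lesssim\ep t^3$. By interpolation $\|\Omega^jZh\|_{H^{100}}\lesssim\ep t^{2\delta}$. The first three estimates now follow from \eqref{fields} and \eqref{sob}.

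The difference $\nabla^\alpha\p h-\omega^\alpha(-1,\omega)\p_r^{|\alpha|+1}h$ is a combination, with coefficients polynomial in $\omega$, of $L\nabla^{\alpha'}h$ and $r^{-1}\Omega\nabla^{\alpha'}h$ with $|\alpha'|=|\alpha|$. By \eqref{fields} its norm $|\cdot|_1$ is $\lesssim\ep t^{-1+}\jb r^{-1/2}$. The subtracted terms form the jet of a plane wave, on which $\nabla^\alpha G$ vanishes. The mean value theorem in $H^1(S^1)$ gives the last estimate.
\end{proof}

Null expressions occur because \eqref{geo} has travelling waves of arbitrary shape. Put
\[
u_0=-\frac{h_t\nabla h}{\rho(1+\rho)},\qquad w=u-u_0 .
\]
On a plane wave $u_0=(1-1/\rho)e$, $D_t=-\rho^{-1}e\cdot\nabla$, $H=\rho^{-3}\Delta h$ and $A_{ij}=0$ for $u=u_0$. So the following become null expressions when we substitute $u=u_0$ and $p=1$:
\begin{enumerate}
\item[(N1)] $\rho_t+\div(\rho u)$ and $\curl(gu+h_t\nabla h)$, of order two;
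\item[(N2)] the expression for $\Box h$ given by \eqref{wave}, of order three;
\item[(N3)] the expression for $\cD p$ given by \eqref{p}, with quadratic part $(\Delta h)^2-|\nabla h_t|^2$;
\item[(N4)] $\rho|V|^2-2(\rho-1)$, with quadratic part $h_t^2-|\nabla h|^2$.
\end{enumerate}
In (N3) and (N4) the remainders are null expressions of order four.

\subsection{The nonlocal terms}

\begin{lem}\label{rough}
For $j\le3$ we have $\|\p_t^ju\|_{H^{40}}+\|\nabla\p_t^jp\|_{H^{40}}\lesssim\ep t^{0+}$ and $\|\p_t^jp\|_\infty\lesssim t^{0+}$.
\end{lem}

\begin{proof}
By Lemma~\ref{basic} the coefficients of $\cD-\Delta$ are $O(\ep^2)$ in $W^{80,\infty}$, and $\|H\|\gtrsim\ep$. Morrey's inequality gives $\operatorname{osc}_{B_t}\pi\lesssim t^\delta\|\nabla\pi\|_{H^1}$. Multiply the equation for $\varphi$ by $\varphi$ and use $\int h_tH=0$. Together with elliptic regularity this gives $\|u\|_{H^{60}}\lesssim\ep^2t^{0+}$.

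Next let $\pi$ be a bounded solution of $\cD\pi-\rho H^2\pi=G$ with $\supp G\subset B_t$, and put $a=\|G\|_{L^1}+\|G\|_{H^k}$, $k\le60$. Multiplication by $\pi$ and elliptic regularity give
\[
\|H\pi\|\lesssim(a\|\pi\|_\infty)^{1/2},\qquad\|\nabla\pi\|_{H^{k+1}}\lesssim a+(a\|\pi\|_\infty)^{1/2}+\ep^2t^{0+}\|\pi\|_\infty ,
\]
where the last term is absent for $k=0$. By the maximum principle $\|\pi\|_\infty\le\operatorname{osc}_{B_t}\pi+\|H\pi\|/\|H\|$. Hence $\|\pi\|_\infty\lesssim\ep^{-2}t^{0+}a$ and $\|\nabla\pi\|_{H^{k+1}}\lesssim\ep^{-1}t^{0+}a$.

We apply this to $\pi=\p_t^j\tilde p$ for $j=0,\dots,3$ in turn. Every term of the source contains two factors from $\p h$, $u$ and their derivatives, and only lower time derivatives of $p$. The time derivatives of $h_t$ and $u$ are eliminated with Lemma~\ref{reduce}. So $a\lesssim\ep^2t^{0+}$ at each step, if we lower $k$ by four each time.
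\end{proof}

\begin{lem}\label{nonlocal}
For $|\alpha|\le20$ we have $|\nabla^\alpha w|_1+|\nabla^\alpha\nabla q|_1\lesssim\ep^2t^{-2+}$. Moreover
\[
\|w\|+\|\nabla q\|\lesssim\ep^2t^{-1+},\qquad\|q\|_\infty\lesssim t^{-8/5},\qquad\|q_t\|_\infty\lesssim t^{-16/15+}.
\]
With $F$ and $\Sigma$ supported in $B_t$, and for $|\alpha|\le10$,
\begin{gather}
\Box h=q\Delta h+F,\qquad|\nabla^\alpha F|_1\lesssim\ep t^{-2+}\bb,\label{box}\\
\begin{gathered}
\Delta(q-|w|^2/2)=(\Delta h)^2-|\nabla h_t|^2+q(\Delta h)^2+\Sigma,\\
|\Sigma|_1\lesssim\ep^2(t^{-2+}\bb^2+t^{-4+}).
\end{gathered}\label{lapq}
\end{gather}
\end{lem}

\begin{proof}
By (N1), $\div w+\div((\rho-1)w)$ and $\curl w+\curl((g-\mathrm{Id})w)$ are null expressions of order two. Suppose $|\nabla^\alpha w|_1\lesssim t^{a+}$ on $B_t$ for $|\alpha|\le k$, where $a\ge-1$. By Lemma~\ref{basic}, the derivatives of order less than $k$ of $\div w$ and $\curl w$ are bounded in $|\cdot|_1$ by $\ep^2t^{a+}\jb r^{-1}\jb\sigma^{-1}$. They are supported in $B_t$, so Lemma~\ref{pot}(a) gives $|\nabla^\alpha w|_1\lesssim\ep^2t^{(a-1)+}$ for $|\alpha|<k$. By Lemma~\ref{rough} we may start with $a=1$, and three steps prove the estimate for $w$.

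Outside $\supp h$ we have $w=u$, so $\Delta(q-|w|^2/2)$ is supported in $B_t$. By \eqref{p} it is a sum of three kinds of terms: the null expression (N3), terms at least quadratic in $w$, and products of one of $q,\nabla q,\nabla^2q,w,\nabla w$ with at least two derivatives of $h$. Using \eqref{B} for undifferentiated $q$, the same three steps prove the estimate for $\nabla q$. Now \eqref{box} and \eqref{lapq} follow from (N2), (N3) and $\jb r^{-1/2}\bb+\bb^2\lesssim t^{-1+}$.

Outside $B_t$, $w$ and $\nabla(q-|w|^2/2)$ are gradients of bounded harmonic functions. They are therefore bounded by $(t+K)^2r^{-2}$ times their suprema, which gives the $L^2$-bounds. The bound on $\|q\|_\infty$ follows from the maximum principle. For $q_t$ we interpolate between $q$ and $\p_t^3q$ on time intervals of length one.
\end{proof}

\subsection{Energy estimates}

\begin{lem}\label{low}
We have $X_8\lesssim1$ and $\|\p h\|_{W^{2,\infty}}\lesssim\ep t^{-1/2}$.
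\end{lem}

\begin{proof}
Let $\phi=\nabla^\alpha\Omega^jh/\ep$ with $|\alpha|\le8$,  $j\le1$. By \eqref{box},
\begin{equation}\label{source}
\|\jb\sigma\Box\phi\|\lesssim t^{-8/5+}.
\end{equation}
So $\|\p\phi\|\lesssim1$. Put $\Psi=r^{1/2}\phi$ and $W=rL\Psi$. On $r\ge t/4$ the norms of $\Psi$, $\Psi_\theta$ and $W$ in $L^2(dr\,d\theta)$ are $\lesssim t^{0+}$. By \eqref{radial},
\[
\tfrac12\Lb(W^2)+\frac{W^2}r+\tfrac12L(\Psi_\theta^2)-\p_\theta(\Psi_\theta L\Psi)=\Big(\frac\Psi{4r}+r^{3/2}\Box\phi\Big)W .
\]
Let $\chi\ge0$ be a smooth function of $r/t$ that vanishes for $r\le t/4$ and equals one for $r\ge t/2$. We multiply by $\chi\cdot(\pi-\arctan\sigma)$ and integrate with respect to $dr\,d\theta$. The derivative of the arctangent produces the positive term $D^2=\iint\chi\jb\sigma^{-2}W^2$. The derivatives of $\chi$ and the term $\Psi W/4r$ contribute $O(t^{-1+})$. By \eqref{source} the last term contributes $O(t^{-3/5+}D)$. Integration in time gives $\int_1^tD^2\lesssim t^{0+}$.

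By \eqref{mult} and \eqref{fields}, the conformal multiplier satisfies
\[
|\mathcal M\phi|\lesssim\jb\sigma\sum_Z|Z\phi|+t\,r^{-1/2}|W|\,\mathbf 1_{r\ge t/2}.
\]
So \eqref{conf} and \eqref{source} give $|\frac d{dt}\mathcal C[\phi]^2|\lesssim t^{-8/5+}+t^{-3/5+}D$. The integral of this over $[t,2t]$ is $\lesssim t^{-1/10+}$, which can be summed over dyadic $t$. Hence $X_8\lesssim1$. The pointwise bound follows from \eqref{sob} for $r\ge t/2$ and from Lemma~\ref{basic} for $r\le t/2$.
\end{proof}

\begin{lem}\label{high}
We have $\|\p h\|_{H^\ell}\lesssim\ep t^{1/2}$.
\end{lem}

\begin{proof}
Put $G=pg^{-1}-u\otimes u$ and $e_\ell=\|\p h\|_{H^\ell}$, so that $e_\ell\gtrsim\ep$. Lemmas~\ref{nonlocal} and \ref{low} and the equation for $D_tu$ give
\[
\|u\|_{W^{1,\infty}}+\|u_t\|_\infty\lesssim\ep^2t^{-1},\qquad\|\p G\|_\infty\lesssim\ep^2t^{-1}+t^{-16/15+},
\]
and $\|u\|+\|\nabla p\|\lesssim\ep^2t^{-1/2}$. We apply the Moser estimates to
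\[
\div u=-\rho_t-\div((\rho-1)u),\qquad\curl u=-\curl\big((g-\mathrm{Id})u+h_t\nabla h\big)
\]
in $H^{\ell-1}$, and to the expression for $\Delta p$ given by \eqref{p} in $H^{\ell-2}$. This yields
\[
\|u\|_{H^\ell}+\|\nabla p\|_{H^{\ell-1}}\lesssim\ep t^{-1/2}\big(e_\ell+\|u\|_{H^\ell}+\|\nabla p\|_{H^{\ell-1}}\big).
\]
Hence $\|u\|_{H^\ell}+\|\nabla G\|_{H^{\ell-1}}\lesssim\ep t^{-1/2}e_\ell$. For $|\alpha|\le\ell$, the commutator of $\nabla^\alpha$ with the operator in \eqref{wave}, applied to $h$, therefore has norm at most a constant times
\[
\|\nabla(u,G)\|_\infty\,e_\ell+\|\nabla(u,G)\|_{H^{\ell-1}}\|\nabla\p h\|_\infty\lesssim(\ep^2t^{-1}+t^{-16/15+})\,e_\ell .
\]
The energy $\sum_\alpha\int(\nabla^\alpha h_t)^2+G^{ij}\nabla^\alpha h_i\nabla^\alpha h_j$ is equivalent to $e_\ell^2$, and Gronwall's lemma gives $e_\ell\lesssim\ep t^{C\ep^2}$.
\end{proof}

\section{The tension}\label{sec:tension}
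It remains to improve the bound on $q$ in \eqref{B}. We introduce a large time $T_0$. By $o(1)$ we mean a quantity that can be made arbitrarily small, uniformly in $T_0/8\le t\le T$, by choosing first $T_0$ large and then $\ep_0$ small. Lemma~\ref{local} on $[0,T_0]$, and the energy inequality with \eqref{source} and Thm.~\ref{ellipsoid} after $T_0$, give
\begin{equation}\label{close}
\|\p(h/\ep-\eta)\|_{H^3}=o(1).
\end{equation}

\begin{thm}\label{tension}
For $T_0\le t\le T$ we have $|q|_1=o(1)\,t^{-8/5}$ on $B_t$.
\end{thm}

For the proof we need three lemmas. In the region $r\ge t/2$ we put $\psi=r^{1/2}h/\ep$, and we call $I=L\psi$ the incoming and $U=\Lb\psi$ the outgoing wave. For $j\le3$, Lemma~\ref{basic} gives
\begin{equation}\label{IU}
\sup_r\big(t|\p_r^jI|_1+\jb\sigma|\p_r^jU|_1\big)+\Big(\int t^2|\p_r^jI|_1^2+\jb\sigma^2|\p_r^jU|_1^2\,dr\Big)^{1/2}\lesssim t^{0+}.
\end{equation}
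For $1\le j\le3$, Lemma~\ref{low} gives the uniform bound $\int\jb\sigma^2|\p_r^jU|_1^2\,dr\lesssim1$, and so
\begin{equation}\label{L1}
\int|\p_r^jU|_1\,dr\lesssim1 .
\end{equation}
By \eqref{radial}, Lemma~\ref{nonlocal} and $2\psi_r=I-U$, we have for $j\le2$
\begin{equation}\label{transport}
\Lb\p_r^jI=L\p_r^jU=-\tfrac12q\,\p_r^{j+1}U+R_j,\qquad|R_j|_0\lesssim t^{-2+}.
\end{equation}
In particular $|L\p_r^jU|_0\lesssim t^{-8/5+}$.

\begin{lem}\label{radiation}
There is a function $Y(\sigma,\theta)$, depending only on $\eta$ and vanishing for $\sigma<-K$, such that for $j\le2$ the function $|\p_\sigma^jY|_0$ lies in $L^1\cap L^2(\R)$ and
\[
\int_{\sigma\le t/2}\big|\p_\sigma^j\big(U(t,t-\sigma,\cdot)-Y(\sigma,\cdot)\big)\big|_0\,d\sigma=o(1).
\]
We have $\|\Delta h/\ep\|^2=\frac14\|Y_\sigma\|_{L^2}^2+o(1)$. If $\hat Y$ is the Fourier transform in $\sigma$, the continuous function $\nu(\lambda)=(2\pi)^{-1}|\hat Y(\lambda,\cdot)|_0^2$ is positive for $\lambda\ne0$.
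\end{lem}

\begin{proof}
Consider the range $\jb\sigma\sim D$. If $t\lesssim D^3$, the $L^2$-norm of $\p_r^jU$ on it is $\lesssim D^{-1+}$ by \eqref{IU}. For larger $t$ we integrate \eqref{transport} from a time $\sim D^3$, which changes this norm by $O(D^{1/2}D^{-9/5+})$. Hence $\jb\sigma^{3/4}\p_r^jU$ is uniformly bounded in $L^2(\sigma\le t/2)$.

This argument, \eqref{IU} and \eqref{transport} also apply to $\eta$ in place of $h/\ep$. So the outgoing wave of $\eta$ converges to a limit $Y$ with the same weighted bounds. By \eqref{close} the difference in the statement is $o(1)$ in $L^2$, and by the weighted bounds also in $L^1$. The formula for $\|\Delta h\|$ follows from $2\psi_{rr}=I_r-U_r$ and Lemma~\ref{basic}.

Since $\|\Box\eta\|$ is integrable, $\eta$ is asymptotic in the energy norm to a free wave $\eta^\infty$, and $Y$ is the radiation field of $\eta^\infty$. By the Fourier representation of radiation fields \cite{Friedlander}, $\nu(\lambda)$ is a positive constant times $|\lambda|\int_{S^1}(|\hat\eta^\infty_t|^2+\lambda^2|\hat\eta^\infty|^2)(\lambda\omega)\,d\omega$. This is $\lim_{s\to\infty}n(s,\lambda)$, which by \eqref{nm} is at least $n(0,\lambda)\exp(-\int_0^\infty|\beta|)>0$.
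\end{proof}

Let $\mathcal Z_t$ be the thin shell $-K\le\sigma\le t^{2/3}$.

\begin{lem}\label{incoming}
On $\mathcal Z_t$ we have, for $j\le1$ and with an error measured in $|\cdot|_0$,
\[
\p_r^jI(t,r)=-\frac12\int_0^{(\sigma+K)/2}q(t-\tau,r+\tau)\,\p_r^{j+1}U(t,r+2\tau)\,d\tau+O(t^{-2+}\jb\sigma).
\]
The error contributes $O(t^{-5/3+})$ to $\int_{\mathcal Z_t}|\p_r^jI\,\p_r^jU|_0\,dr$.
\end{lem}

\begin{proof}
Integrate \eqref{transport} along the ray $(t-\tau,r+\tau)$, which leaves the support at $\tau=(\sigma+K)/2$. Then replace $\p_r^{j+1}U(t-\tau,r+\tau)$ by $\p_r^{j+1}U(t,r+2\tau)$. The two points lie on an outgoing ray, so the values differ by $O(\tau t^{-8/5+})$. The resulting error is $O(t^{-16/5+}\jb\sigma^2)$, which is admissible on $\mathcal Z_t$. Finally, $\int_{\mathcal Z_t}\jb\sigma|\p_r^jU|_1\,dr\lesssim t^{1/3+}$ by \eqref{IU}.
\end{proof}

Let $\kappa(t)$ be the limit of $q(t,x)$ as $|x|\to\infty$.

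\begin{lem}\label{identities}
On $B_t$ we have $|q-\kappa|_1\lesssim\ep^2t^{-8/5}$. Moreover
\begin{equation}\label{two}
\iint_{\mathcal Z_t}IU\,dr\,d\theta=o(t^{-8/5}),\qquad \kappa\,\|Y_\sigma\|_{L^2}^2-4\iint_{\mathcal Z_t}I_rU_r\,dr\,d\theta=o(t^{-8/5}).
\end{equation}
\end{lem}

\begin{proof}
We use the norm $\|\cdot\|_*$ and the potential $\mathcal N$ of Lemma~\ref{pot}. Put
\[
G_0=h_t^2-|\nabla h|^2-\div\frac{xh^2}{2t^2},\qquad G_1=(\Delta h)^2-|\nabla h_t|^2-\div\frac{xh_t^2}{2t^2}.
\]
For $r\ge t/2$, a direct calculation gives
\begin{align*}
\frac{rG_0}{\ep^2}&=IU+\frac{t^2-r^2}{rt^2}\psi\psi_r-\frac{\psi_\theta^2+\psi^2/4}{r^2}-\frac{\psi^2}{2t^2},\\
\frac{rG_1}{\ep^2}&=-I_rU_r+\frac{t^2-r^2}{rt^2}\psi_t\psi_{tr}-\frac{\psi_{t\theta}^2+\psi_t^2/4}{r^2}-\frac{\psi_t^2}{2t^2}\\
&\qquad+\frac{\psi_{\theta\theta}+\psi/4}{r^2}\Big(\psi_{rr}+\frac{r^{1/2}\Delta h}\ep\Big).
\end{align*}
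By Lemma~\ref{basic}, all terms but the first are $O(t^{-2+})$ in $L^1(dr;L^2(S^1))$. By \eqref{IU}, the first terms are $O(t^{-5/3+})$ in this norm outside $\mathcal Z_t$. The region $r\le t/2$ contributes $O(\ep^2t^{-2+})$ to $\|G_0\|_{L^1}$ and $\|G_1\|_*$, by the weighted $L^2$-bound on $\bb$ and, for $r\le1$, the pointwise bound. Thus
\begin{equation}\label{G}
\|G_0-\ep^2r^{-1}IU\,\mathbf 1_{\mathcal Z_t}\|_{L^1}+\|G_1+\ep^2r^{-1}I_rU_r\mathbf 1_{\mathcal Z_t}\|_*\lesssim\ep^2t^{-5/3+}.
\end{equation}

Since $q-|w|^2/2$ is bounded, the right side of \eqref{lapq} has integral zero, and
\[
q-\kappa=\frac{|w|^2}2+\mathcal N\div\frac{xh_t^2}{2t^2}+\mathcal N\big(G_1+q(\Delta h)^2+\Sigma\big).
\]
The first two terms are $O(\ep^2t^{-2+})$ in $|\cdot|_1$, by Lemmas~\ref{nonlocal} and \ref{pot}(a). We have $\|\Sigma\|_*\lesssim\ep^2t^{-2+}$, and $\|q(\Delta h)^2\|_*\lesssim\ep^2t^{-8/5}$ by Lemma~\ref{low}. Lemma~\ref{incoming}, \eqref{L1} and \eqref{G} give $\|G_1\|_*\lesssim\ep^2t^{-8/5}$. No factor $t^{0+}$ is lost in these last two estimates. Lemma~\ref{pot}(b) now proves the first claim.

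The second identity in \eqref{two} is the vanishing of the integral of \eqref{lapq}, combined with \eqref{G}, the first claim and Lemma~\ref{radiation}. For the first identity we use $\cE=\cA$, i.e., $\int(\rho|V|^2-2(\rho-1))=0$. By (N4), the integrand is $h_t^2-|\nabla h|^2$ plus a null expression of order four plus $O(\ep^2\bb^2|w|+|w|^2)$. So $\int G_0=O(\ep^2t^{-2+})$, and \eqref{G} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tension}]
By Lemma~\ref{identities} it suffices to show $\kappa(t)=o(t^{-8/5})$. Put
\[
\Gamma(\tau)=\iint Y(\sigma,\theta)Y(\sigma-\tau,\theta)\,d\sigma\,d\theta=\int\nu(\lambda)\cos\lambda\tau\,d\lambda,\qquad\mathsf k(\tau)=-\tfrac12\Gamma'(2\tau)
\]
for $\tau\ge0$. Then $\mathsf k,\mathsf k',\mathsf k''\in L^1(0,\infty)$, $\mathsf k(0)=0$ and $\mathsf k'(0)=\|Y_\sigma\|_{L^2}^2>0$. Fix $t\in[T_0,T]$, let $\tilde\kappa=\kappa\mathbf 1_{[t/4,t]}$, and put
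\[
y(s)=\int_0^\infty\mathsf k(\tau)\,\tilde\kappa(s-\tau)\,d\tau .
\]

Let $s\in[t/2,t]$. We insert Lemma~\ref{incoming} into the identities \eqref{two} at time $s$, and replace $q$ by $\kappa$ and $U$ by $Y$. By \eqref{B} and Lemmas~\ref{radiation} and \ref{identities}, this costs $o(t^{-8/5})$. So does the extension of the $\sigma$-integrals from $\mathcal Z_s$ to $\R$. Since $\p_r=-\p_\sigma$, we find, up to such errors,
\[
\iint IU=y(s),\qquad\iint I_rU_r=\frac12\int_0^\infty\Gamma'''(2\tau)\tilde\kappa(s-\tau)\,d\tau=-\frac14(\mathsf k''*\tilde\kappa)(s).
\]
As $y''=\mathsf k'(0)\tilde\kappa+\mathsf k''*\tilde\kappa$, the identities say that $y$ and $y''$ are $o(t^{-8/5})$ on $[t/2,t]$. By interpolation so is $y'$. Hence
\[
E:=(\p_s+1)^2y=\mathsf k'(0)\tilde\kappa+(\mathsf k''+2\mathsf k'+\mathsf k)*\tilde\kappa
\]
is $o(t^{-8/5})$ on $[t/2,t]$, and it is $O(t^{-8/5})$ everywhere.

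The Laplace transform of this convolution operator is $(z+1)^2\hat{\mathsf k}(z)$, where
\[
\hat{\mathsf k}(z)=\int\frac{\lambda^2\nu(\lambda)}{z^2+4\lambda^2}\,d\lambda\qquad(\Re z>0).
\]
It has no zero with $\Re z\ge0$. Indeed, for $\Re z>0$ it is positive if $z$ is real, and it has nonzero imaginary part otherwise. At $z=0$ it equals $\frac14\int\nu>0$. At $z=2i\lambda\ne0$ its imaginary part is a nonzero multiple of $\nu(\lambda)$, which is positive by Lemma~\ref{radiation}.

The Paley--Wiener theorem \cite[Ch.~2]{GLS} states that a convolution operator $c+\mathsf k_1*{}$, with $c\ne0$ and $\mathsf k_1\in L^1(0,\infty)$, whose Laplace transform has no zero in $\Re z\ge0$, has an inverse $c^{-1}+\mathsf k_2*{}$ with $\mathsf k_2\in L^1(0,\infty)$. Here $\mathsf k_2$ depends only on $\eta$, so
\[
|\kappa(t)|\le C\sup_{[t/2,t]}|E|+\sup|E|\int_{t/2}^\infty|\mathsf k_2|=o(t^{-8/5}).\qedhere
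\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{local} and Thm.~\ref{ellipsoid}, for every $T_0$ and small $\ep_0$ the solution exists on $[0,T_0]$ and satisfies \eqref{B} on $[1,T_0]$ with $2K/3$ in place of $K$. Suppose that \eqref{B} holds on $[1,T]$ with $T\ge T_0$. We claim that it holds with $3K/4$, if $T_0$ is large and $\ep_0$ is small, independently of $T$.

Let $t\ge T_0$. The bounds on $X_0$ and $\|\p h\|_{H^\ell}$ are improved by Lemmas~\ref{low} and \ref{high}, whose constants do not depend on $T_0$. The bound on $q$ is improved by Thm.~\ref{tension}, and the lower bounds by Lemma~\ref{nonlocal} and \eqref{close}. Outside $\supp h$ the characteristic speeds of \eqref{wave} are at most $|w|+\sqrt p\le1+Ct^{-8/5}$. So the radius of the support, minus $t$, grows by at most $CT_0^{-3/5}$ after $T_0$. This proves the claim.

By continuity and the criterion of Lemma~\ref{local}, the solution is global and satisfies \eqref{B} for all $t\ge1$. It is a geodesic by Lemma~\ref{reduce}. The decay estimates follow from Lemmas~\ref{nonlocal} and \ref{low}. By \eqref{source}, $\|\Box h\|$ is integrable in time, which gives $h^+$.
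\end{proof}

\section{Examples}\label{sec:ex}
Let $\chi$ be a smooth radial function, supported in a given ball $B$ about the origin, with $\hat\chi>0$. The product of a Gaussian with the convolution square of a radial bump function will do.

\subsection{Generic profiles}
Every profile with $\eta_0\ne0$ yields admissible data
\begin{equation}\label{data}
h_0=\ep\eta_0,\qquad h_1=\ep(\eta_1-c_\ep\eta_0)
\end{equation}
for a unique constant $c_\ep=O(\ep^2)$.

\begin{cor}\label{generic}
Among the profiles supported in $B$ there is a $C^\infty$-open and dense set for which the horizontal geodesics with data \eqref{data} are global and scatter for all small $\ep$.
\end{cor}

\begin{proof}
Theorem~\ref{main} covers a neighborhood of each nondegenerate profile, so we only have to show that these are dense. Add to $\eta_0$ and $\eta_1$ linear combinations of $\chi,\p_1\chi,\p_2\chi$, with coefficient vectors $a,b\in\R^3$. The Fourier transforms of these three functions are independent on every circle. Since $\eta_0,\eta_1$ are real, complex and real dependence on a circle are equivalent. If the new pair is dependent on $|\xi|=\lambda$, then projection to the span of the three functions gives
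\[
\cos\vartheta\,(a+a_0(\lambda))+\sin\vartheta\,(b+b_0(\lambda))=0
\]
for some $\vartheta$, where $a_0,b_0$ are smooth curves in $\R^3$. The pairs $(a,b)$ for which this happens form a smooth image of a five-dimensional manifold, hence a null set in $\R^6$. Choose a small pair outside it. Subtracting a small multiple of $\eta_0$ from $\eta_1$ restores $\int\nabla\eta_0\cdot\nabla\eta_1=0$ and keeps the independence.
\end{proof}

\subsection{A bump pushed sideways}
For every $a>0$ the profile $\eta_0=\chi$, $\eta_1=\p_1(\chi(\cdot/a))$ is nondegenerate. By Thm.~\ref{ellipsoid},
\[
\frac{P(0)}{P(\infty)}=\frac{\|\nabla\eta_1\|^2\,\|\nabla\eta_0\|^2}{\|\eta_1\|^2\,\|\Delta\eta_0\|^2}=\frac1{a^2}.
\]
So along the global geodesics of Thm.~\ref{main} the tension can rise or fall by an arbitrarily large factor. On the other hand, rotationally symmetric profiles are degenerate, and the theorem makes no claim about them.

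\appendix
\section{Formulas for the wave operator.}
Here we collect the standard identities used above. First,
\begin{equation}\label{fields}
(t+r)L=S+\omega\cdot\Lambda,\qquad\sigma\Lb=S-\omega\cdot\Lambda,\qquad\frac tr\,\Omega=\omega_1\Lambda_2-\omega_2\Lambda_1 .
\end{equation}
So $\jb\sigma\p\phi$, $tL\phi$ and $tr^{-1}\Omega\phi$ are controlled by the $Z\phi$, in $|\cdot|_0$ and in $|\cdot|_1$. The span of the $Z$ is closed under commutators with $\nabla$ and $\Omega$. Integration in $r$, and the Sobolev embedding for $r\le1$, give
\begin{equation}\label{sob}
\jb r^{1/2}|\phi|_0\lesssim\|\phi\|_{H^2}.
\end{equation}
For $\Psi=r^{1/2}\phi$ we have
\begin{equation}\label{radial}
L\Lb\Psi=r^{-2}(\Psi_{\theta\theta}+\Psi/4)+r^{1/2}\Box\phi .
\end{equation}
For compactly supported $\phi$, Morawetz's conformal identity in the plane reads
\begin{equation}\label{conf}
\frac12\frac d{dt}\mathcal C[\phi]^2=\int\Box\phi\cdot\mathcal M\phi\,dx,\qquad\mathcal M\phi=t(S\phi+\phi)+x\cdot\Lambda\phi ,
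\end{equation}
and the multiplier can also be written as
\begin{equation}\label{mult}
\mathcal M\phi=\frac{(t+r)^2}{2r^{1/2}}\,L\Psi+\frac{\sigma^2}2\Lb\phi-\frac{\sigma^2}{4r}\phi .
\end{equation}

\section{The Newton potential}

\begin{lem}\label{pot}
Let $t\ge1$, let $G$ be supported in $B_t$, and put
\[
\mathcal NG(x)=\frac1{2\pi}\int\log\frac{|x-x'|}t\,G(x')\,dx',\qquad\|G\|_*=\int|G|_0\Big(1+\Big|\log\frac rt\Big|\Big)r\,dr .
\]
\begin{enumerate}
\item[(a)] If $|G|_1\le\jb r^{-1}\jb\sigma^{-1}$, then $|\nabla\mathcal NG|_1\lesssim t^{-1}\log^2(2t)$ for all $r$.
\item[(b)] On $B_t$ we have $|\mathcal NG|_1\lesssim\|G\|_*$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The operator $\nabla\mathcal N$ is equivariant under rotations. By Minkowski's inequality, $|\nabla\mathcal NG|_1$ is therefore bounded by the convolution of $|x|^{-1}$ with $|G|_1$. The integral of $|x-x'|^{-1}$ over the circle $|x'|=r'$ is $\lesssim1+\log^+(r'/|r-r'|)$. Now use $\jb r^{-1}\jb\sigma^{-1}\lesssim t^{-1}(\jb r^{-1}+\jb\sigma^{-1})$ and integrate in $r'$.

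(b) With $r_>=\max(r,r')$ and $r_<=\min(r,r')$ we have
\[
\log\frac{|x-x'|}t=\log\frac{r_>}t-\sum_{j\ge1}\frac1j\Big(\frac{r_<}{r_>}\Big)^j\cos j(\theta-\theta').
\]
For $r\le t+K$ this kernel maps $L^2(S^1)$ to $H^1(S^1)$ with norm $\lesssim1+|\log(r'/t)|$.
\end{proof}

\end{document}
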